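# One-Sided Flux Estimates and Uniform Boundary Observability of Waves in Cut Periodic Media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove boundary observability for waves in a medium of period $h$ that is cut by an arbitrary smooth boundary, uniformly for all frequencies up to a fixed multiple of $1/h$. The medium is either a cut finite element discretization on a periodic mesh or a wave equation with Hölder continuous periodic coefficients. The only geometric hypothesis is the geometric control condition, and every time larger than the control time is admissible. For finite elements, the constants are independent of the cut and the polynomial degree, and the scale $1/h$ is optimal at each fixed degree. For periodic coefficients, the range of uniformly controllable eigenvalues increases from order $h^{-2/3}$ to order $h^{-2}$. The proof establishes a local flux estimate at the wavelength scale. A multiplier along inward normals then bounds the flux, and a limit measure yields the control condition.

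## 1 Introduction

Boundary controllability of the wave equation is equivalent to an observability inequality, which bounds the energy of a free wave by its boundary flux [18]. The inequality holds under the geometric control condition of Bardos, Lebeau and Rauch [5]. It need not survive the introduction of a small length $h$. Meshes and periodic materials support waves of frequency comparable with $1/h$ that hardly propagate [2, 14]. The natural question is whether observability is uniform for the eigenvalues $\lambda\le\delta^2h^{-2}$, with $\delta$ small and fixed.

For discretizations, Infante and Zuazua [14] answered this question on an interval, and Zuazua [25] on a square. Their discrete multipliers use the alignment of the boundary with the grid. Ervedoza [11] and Miller [20] treat general finite element meshes, but reach only $\lambda\lesssim h^{-s}$ with $s<2$. Stabilized space-time methods approximate controls without such an inequality [7]. To our knowledge, the question has remained open for general curved domains; see the surveys [12, 26].

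For periodic coefficients the problem goes back to Lions [18]. Castro and Zuazua [9] identified the scale $h^{-2}$ in one dimension. In several dimensions, Lin and Shen [17] proved uniform boundary controllability for $\lambda\lesssim h^{-2/3}$ and large times. For a single normalized eigenfunction, Kenig, Lin and Shen [15] bounded the squared flux norm above by $C\lambda(1+h\lambda)$ when $h^2\lambda<1$, and below by $c\lambda$ when $h\lambda$ is small.

Comparison with the limit equation cannot reach the frequency $k=\delta/h$, because the phase error over unit time is then unbounded. We compare only over one wavelength. For finite elements, one ingredient is the one-sided argument of Burman, Hansbo, Larson and Larsson [1]. They split a function near the boundary, control its regular part on inward segments, and apply cell-scale inverse estimates only to the residual. We use this splitting at the cell scale, and our finite element estimate at the wavelength scale has a similar form. In both models we replace the cut medium by a single Bloch band with a source on the boundary, without estimating the discrete function outside the domain. The dispersion relation of that band is kept exactly.

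**Main Results.** Let $\gamma_hu$ be the boundary flux of a wave and $E(u)$ its energy.

- If $\Gamma_0\subset\partial\Omega$ satisfies the geometric control condition in a time less than $T$, then
$$
cE(u)\le\int_0^T\|\gamma_hu\|_{\Gamma_0}^2\,dt\le\int_0^T\|\gamma_hu\|_{\partial\Omega}^2\,dt\le CE(u)\tag{1.1}
$$
for all waves composed of eigenvalues $\lambda\le\delta^2h^{-2}$ (Theorem 5.3). This holds for both media. For finite elements, $\delta,c,C$ are independent of the cut and the degree.
- All these modes are controllable at a uniformly bounded cost, and each normalized eigenfunction among them has squared flux norm comparable with $\lambda$ (Corollary 5.4).

**Position Relative to the Closest Work.** Lebeau [16] reached the frequency scale $1/h$ with Bloch waves and defect measures. His theorem concerns a smooth oscillating density, a fixed principal part and observation in an interior region. Boundary observation also requires a sharp bound on the flux, which is the content of Theorem 4.5.

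The discretization and Lemma 2.1 come from [1], which studies the Poisson problem. Their factor $p^2/h$ is what makes our constants independent of the degree. For periodic coefficients, the Lipschitz estimate of Avellaneda and Lin [3] replaces it. Deducing a flux bound from a convergence rate is also a known device in homogenization [23]. Our multiplier is of Morawetz type [21]. The boundary identity for limit measures follows the pattern of Gérard and Leichtnam [13], and the passage from such an identity to rays is studied in [8]. The removal of low frequencies is the argument of [5].

**Organization.** Section 2 defines the two models. Section 3 shows that the scale $1/h$ is optimal. Section 4 proves the flux estimate, and Section 5 proves observability. Section 6 states the conclusions and limitations.

## 2 Problem Setting and Discrete Method

**Standing Assumptions.**

- **(A1)** The domain $\Omega\subset\mathbb R^d$ is bounded and connected, with $C^\infty$ boundary $\Gamma$ and exterior normal $n$. The set $\Gamma_0\subset\Gamma$ is nonempty and relatively open.
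- **(A2)** In model (F), $d\in\{2,3\}$ and the mesh is any translate of $h\mathcal T$, where $\mathcal T$ is a fixed conforming $\mathbb Z^d$-periodic simplicial mesh. The degree $p\ge1$ is arbitrary, and integrals are exact.
- **(A3)** In model (H), $d\ge2$ and $\sigma$ is a real, symmetric, uniformly positive, Hölder continuous matrix that is periodic on a lattice. Its homogenized matrix is the identity, as can be arranged by a linear change of variables.
- **(A4)** Constants are independent of $h$, $p$, the translation of the mesh and the frequency $k$.

Functions are complex valued, and $(\cdot,\cdot)_S$ and $\|\cdot\|_S$ refer to $L^2(S)$.

### 2.1 The Two Models

*Model (F).* An element is active if it meets $\Omega$, and cut if it also meets $\Gamma$. Let $V_h$ be the continuous piecewise polynomials of degree $p$ on the active elements.

For small $h$, [1, Section 2.3] constructs a partition $\{\Gamma_{\mathcal P}\}$ of $\Gamma$ and patches $\mathcal P$ of complete active elements. The patches have diameter $O(h)$ and bounded overlap, and $\mathcal P$ contains the inward normal segments of length $c_*h$ based on $\Gamma_{\mathcal P}$. Let $E_{\mathcal P}v$ be a best approximation of $v$ in the $H^1(\mathcal P)$-seminorm by a single polynomial of degree $p$. Set
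$$
\begin{aligned}
s_h(v,w)&=\sum_{\mathcal P}\bigl(\nabla(v-E_{\mathcal P}v),\nabla(w-E_{\mathcal P}w)\bigr)_{\mathcal P},\qquad \gamma_hv=\partial_nv-\beta_0p^2h^{-1}v,\\
A_h(v,w)&=(\nabla v,\nabla w)_\Omega-(\gamma_hv,w)_\Gamma-(v,\partial_nw)_\Gamma+s_h(v,w).
\end{aligned}
$$
Define $L_h$ on $V_h$ by $(L_hv,w)_\Omega=A_h(v,w)$, and write $\|v\|_{s_h}^2=s_h(v,v)$.

**Lemma 2.1 (One-Sided Inverse Estimate [1, Section 4.3]).** Let $U_h=\{x\in\Omega:\operatorname{dist}(x,\Gamma)<c_*h\}$. Then
$$
h\|\partial_nv\|_\Gamma^2\le C_{\rm inv}\,p^2\bigl(\|\nabla v\|_{U_h}^2+\|v\|_{s_h}^2\bigr)\qquad\forall v\in V_h.
$$

*Proof.* The statement in [1] has $\Omega$ in place of $U_h$, so we recall the argument. Write $v=q+r$ with $q=E_{\mathcal P}v$. On each inward segment $q$ is a polynomial of one variable. The endpoint inverse inequality bounds $h\|\partial_nq\|^2_{\Gamma_{\mathcal P}}$ by $Cp^2\|\nabla q\|^2$ over the union of these segments, where we substitute $q=v-r$. The inverse trace inequality on complete elements [1, Section 4.2] bounds $h\|\partial_nr\|_{\Gamma_{\mathcal P}}^2$ by $Cp^2\|\nabla r\|_{\mathcal P}^2$. Sum over the patches. ∎

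We fix $\beta_0\ge2C_{\rm inv}+\frac12$. Young's inequality gives
$$
2|(\partial_nv,v)_\Gamma|\le\tfrac12\bigl(\|\nabla v\|_{U_h}^2+\|v\|_{s_h}^2\bigr)+(\beta_0-\tfrac12)p^2h^{-1}\|v\|_\Gamma^2.\tag{2.1}
$$

*Model (H).* Here $L_h=-\operatorname{div}(\sigma(x/h)\nabla)$ with Dirichlet conditions, and $\gamma_hv=n\cdot\sigma(x/h)\nabla v$. The eigenfunctions belong to $C^1(\overline\Omega)$ and satisfy $|\gamma_hv|\asymp|\nabla v|$ on $\Gamma$.

### 2.2 Filtered Waves

In both models $L_h$ is real and self-adjoint, and $(L_hv,v)_\Omega\gtrsim\|v\|_{H^1(\Omega)}^2$. Let $\mathcal H_h(k)$ be the span of its eigenfunctions with eigenvalues at most $k^2$. A solution of $u''+L_hu=0$ with values in this space has the form
$$
u(t)=\sum_{\omega}e^{-i\omega t}u_\omega,\qquad L_hu_\omega=\omega^2u_\omega,\tag{2.2}
$$
where $\omega$ takes both signs. Its energy is
$$
E(u)=\|u'\|_\Omega^2+(L_hu,u)_\Omega=2\sum_\omega\omega^2\|u_\omega\|_\Omega^2.
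$$

### 2.3 Rays and the Control Condition

A *ray* is a Lipschitz curve $x(t)$ in $\overline\Omega$ with $|x'|=1$ almost everywhere and
$$
x''=-n(x)\,\mathfrak m
$$
in distributions, where $\mathfrak m$ is a nonnegative measure carried by $\{t:x(t)\in\Gamma\}$. This includes specular reflection and gliding along $\Gamma$. We use the geometric control condition of [5] in the following form.

**(G)** Every ray defined on $(0,T_0)$ satisfies $\mathfrak m\{t:x(t)\in\Gamma_0\}>0$.

As in [5], a ray that touches $\Gamma_0$ without being deflected does not count.

**Remark 2.2 (Examples).** For $\Gamma_0=\Gamma$, condition (G) holds whenever $T_0>\operatorname{diam}\Omega$. It also holds if $\Gamma_0\supset\{x\in\Gamma:(x-x_0)\cdot n>0\}$ and $T_0>2\max_{\overline\Omega}|x-x_0|$. Indeed, a ray violating (G) would satisfy $((x-x_0)\cdot x')'\ge1$.

## 3 The Band-Edge Barrier

The obstruction at frequency $1/h$ is the vanishing group velocity familiar from [14, 26]. We record it for model (F). For periodic coefficients, see [2, 9].

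**Proposition 3.1 (Optimality of the Filtering Scale).** In model (F), fix $p$ and $T$. There is a constant $C_p$ such that, for all small $h$, some nonzero wave with values in $\mathcal H_h(C_p/h)$ satisfies
$$
\int_0^T\|\gamma_hu\|_\Gamma^2\,dt\le C_{p,T}\,h\,E(u).
$$

*Proof.* Constants in this proof may depend on $p$. In a periodic local basis on $\mathcal T$, the stiffness and mass matrices are finite convolutions with Hermitian symbols $S(\theta)$ and $M(\theta)>0$. Let $\lambda_*$ be the least number for which $Q=\lambda_*M-S$ is nonnegative for all $\theta$. Choose $\theta_*$ and $e\ne0$ with $Q(\theta_*)e=0$. Since $Q\ge0$, the form $\partial_jQ(\theta_*)$ vanishes on $\ker Q(\theta_*)$. Hence $Q(\theta_*)e_j=-\partial_jQ(\theta_*)e$ has a solution $e_j$.

Take $0\ne\chi\in C_c^\infty(\Omega)$. Let $w\in V_h$ have, in the cell with index $m$ and position $x_m$, the coefficients
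$$
e^{i\theta_*\cdot m}\Bigl(\chi(x_m)e-ih\sum_j\partial_j\chi(x_m)e_j\Bigr).
$$
By Taylor expansion, the convolution with symbol $Q$ maps this sequence to $O(h^2)$. With $k^2=\lambda_*h^{-2}$ we obtain
$$
\|w\|_\Omega\asymp1,\qquad\|(L_h-k^2)w\|_\Omega\lesssim1,\qquad\gamma_hw=0.
$$
Let $w_0$ be the projection of $w$ onto $\mathcal H_h(2k)$, and set $u(t)=e^{-it\sqrt{L_h}}w_0$. The spectral theorem gives $E(u)\asymp h^{-2}$ and $\|L_h^{1/2}(u(t)-e^{-ikt}w)\|_\Omega\lesssim1+t$. Lemma 2.1 and (2.1) then give $\|\gamma_hu(t)\|_\Gamma^2\lesssim(1+t)^2h^{-1}$. ∎

## 4 One-Sided Flux Analysis

Fix $k\ge1$ and dilate space by $k$. The domain becomes $\Omega_k=k\Omega$, with boundary $\Gamma_k$, and the period becomes
$$
\eta=kh.
$$
We write $L$ and $\gamma$ for the operators corresponding to $k^{-2}L_h$ and $k^{-1}\gamma_h$, and $A$, $s$ for the forms on the dilated mesh. The domains $\Omega_k$ are uniformly smooth. Unlabeled norms are taken over $\Omega_k$, or over $\mathbb R^d$ for functions defined there.

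Let $\tau$ be the signed distance to $\Gamma_k$, positive inside, and set
$$
\rho=(1+|\tau|)^{-2},\qquad
|||v|||_\rho^2=\|\rho v\|^2+\|\rho\nabla v\|^2+\|v\|_s^2+p^2\eta^{-1}\|v\|_{\Gamma_k}^2.
$$
The last two terms are absent in model (H). In model (F), Lemma 2.1 reads
$$
\|\partial_nv\|_{\Gamma_k}+\|\gamma v\|_{\Gamma_k}\lesssim p\eta^{-1/2}|||v|||_\rho.\tag{4.1}
$$

### 4.1 Degree-Independent Cutoffs

Weighted estimates require multiplication of discrete functions by cutoffs. Vertex splittings that are stable in $p$ go back to [22]. An explicit one suffices here. For a vertex $x_i$ with hat function $\ell_i$, set
$$
\Pi_iv=\ell_i\bigl(v+p^{-1}(x_i-x)\cdot\nabla v\bigr),\qquad \chi\star v=\sum_i\chi(x_i)\Pi_iv.
$$

**Lemma 4.1 (Vertex Splitting).** The operators $\Pi_i$ preserve the finite element space and sum to the identity. On each element $T$,
$$
\|\Pi_iv\|_T+\eta\|\nabla\Pi_iv\|_T\lesssim\|v\|_T+\eta\|\nabla v\|_T.
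$$

*Proof.* By Euler's identity, the factor multiplying $\ell_i$ has degree at most $p-1$. On a subsimplex containing $x_i$ its derivative term is tangential, and on any other subsimplex $\ell_i=0$. Thus $\Pi_iv$ is continuous. The sum is $v$ because $\sum_i\ell_i(x_i-x)=0$.

In the estimate, only the term $p^{-1}\ell_i((x_i-x)\cdot\nabla)\nabla v$ needs an argument. Write $\ell_i(x_i-x)=\sum_j\ell_i\ell_j(x_i-x_j)$ and apply the Bernstein inequality [6]
$$
\sum_{i<j}\|(\ell_i\ell_j)^{1/2}(x_i-x_j)\cdot\nabla q\|_T^2\le p(p+d)\|q\|_T^2,\qquad q\in\mathbb P_p,
$$
to the components of $\nabla v$. ∎

### 4.2 Flux Control at the Wavelength Scale

**Lemma 4.2 (Local Flux Estimate).** Let $\eta$ be sufficiently small, let $u$ be a finite sum of eigenfunctions, and set $z=(L+1)u$ and $Y=\|\rho z\|+\|\rho\nabla z\|$. Then
$$
|||u|||_\rho\lesssim\|\rho z\|,\qquad\|\gamma u\|_{\Gamma_k}\lesssim Y.\tag{4.2}
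$$
In model (F), the solution $U\in H_0^1(\Omega_k)$ of $(1-\Delta)U=z$ also satisfies
$$
\|\rho(u-U)\|+\|\gamma u-\partial_nU\|_{\Gamma_k}\lesssim\eta^{1/2}Y.\tag{4.3}
$$

*Proof.* Let $\rho_\epsilon=(1+\epsilon(\tau-1)_+)^{-2}$. This weight equals one for $\tau\le1$, satisfies $|\nabla\rho_\epsilon|\le2\epsilon\rho_\epsilon$, and is comparable with $\rho$ on $\Omega_k$ for fixed $\epsilon$.

*Model (F).* For a discrete function $v$, put $w=\rho_\epsilon^2\star v$. Then $w=v$ on the cut elements and patches. On every other element, Lemma 4.1 gives
$$
\|w-\rho_\epsilon^2v\|_T+\|\nabla w-\rho_\epsilon^2\nabla v\|_T\lesssim\epsilon\,(\max_T\rho_\epsilon^2)\|v\|_{H^1(T)}.
$$
Fix $\epsilon$ small. Since (2.1) involves only the region where $\rho_\epsilon=1$,
$$
\operatorname{Re}\bigl(A(v,w)+(v,w)\bigr)\gtrsim|||v|||_\rho^2,\qquad|||w|||_{1/\rho}\lesssim|||v|||_\rho.\tag{4.4}
$$
The choice $v=u$ proves the first bound in (4.2).

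The same weighted test for $U$, followed by elliptic regularity on unit balls, gives $\sum_{m\le3}\|\rho\nabla^mU\|\lesssim Y$. In particular, the trace inequality on inward segments gives $\|\partial_nU\|_{\Gamma_k}\lesssim Y$. Extend $U$ by higher-order reflection to a fixed neighborhood of $\Omega_k$.

There is a conforming interpolant $\pi U$ whose error $e=U-\pi U$ satisfies
$$
p\eta^{-1}\|e\|_T+\|\nabla e\|_T\lesssim\eta p^{-2}\|U\|_{H^3(T)}.
$$
This is [19, Theorem B.4] for $p\ge2$, and nodal interpolation for $p=1$. On a ball $B_{\mathcal P}\supset\mathcal P$ of radius $O(\eta)$, there is a polynomial $q$ of degree $p$ with [4]
$$
p\eta^{-1}\|\nabla(U-q)\|_{B_{\mathcal P}}+\|\nabla^2(U-q)\|_{B_{\mathcal P}}\lesssim p^{-1}\|U\|_{H^3(B_{\mathcal P})}.
$$
Apply the trace inequality $\|y\|_{\Gamma_k\cap T}^2\lesssim\eta^{-1}\|y\|_T^2+\|y\|_T\|\nabla y\|_T$ to $e$ and $\nabla(U-q)$. Apply the inverse trace inequality on complete elements to $q-\pi U$. This yields
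$$
\|e\|_{\Gamma_k}\lesssim\eta^{3/2}p^{-5/2}Y,\qquad
\|\partial_ne\|_{\Gamma_k}\lesssim\eta^{1/2}p^{-1}Y,\qquad
\|\pi U\|_s\lesssim\eta p^{-2}Y.\tag{4.5}
$$
By Green's formula, the residual $v=u-\pi U$ satisfies, for all discrete $w$,
$$
A(v,w)+(v,w)=(\nabla e,\nabla w)+(e,w)-(\partial_ne,w)_{\Gamma_k}-(e,\gamma w)_{\Gamma_k}-s(\pi U,w).
$$
Hence (4.1), (4.4) and (4.5) give $|||v|||_\rho\lesssim\eta p^{-3/2}Y$. The inverse estimate (4.1), applied to this residual, gives $\|\gamma v\|_{\Gamma_k}\lesssim(\eta/p)^{1/2}Y$. By (4.5), $\gamma\pi U-\partial_nU$ obeys the same bound. This proves (4.3) and the second bound in (4.2).

*Model (H).* The test function $\rho_\epsilon^2u$ gives the first bound. Let $H=1-(L+1)^{-1}1$, so that $0\le H\le1$. The boundary Lipschitz estimate [3, 23] states that a solution of $Lw=F$ vanishing on the boundary has its gradient on a boundary ball of fixed radius bounded by $C(\|w\|_\infty+\|F\|_\infty)$, uniformly in the period. Thus $|\gamma H|\lesssim1$. Iteration of Caccioppoli's inequality on concentric balls, followed by local boundedness, gives $H\lesssim e^{-c\tau}\lesssim\rho^2$.

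Set $Z=(L+1)^{-1}|z|^2$. The resolvent preserves positivity, so Cauchy–Schwarz gives $|u|^2\le(1-H)Z$. Divide by $\tau^2$ and let $\tau\to0$ along an inward segment. Then $|\gamma u|^2\le|\gamma H|\,|\gamma Z|$, and Green's formula gives
$$
\|\gamma u\|_{\Gamma_k}^2\lesssim-\int_{\Gamma_k}\gamma Z=\int_{\Omega_k}H|z|^2\lesssim\|\rho z\|^2.\qquad∎
$$

For the rest of this section let $u\in\mathcal H_h(2k)$, and write
$$
f=(L-1)u,\qquad g=\gamma u,\qquad X=\|\rho u\|+\|f\|.
$$
Since $f\in\mathcal H_h(2k)$, we have $\|\nabla f\|\lesssim\|f\|$. Lemma 4.2 with $z=2u+f$ and the Poincaré inequality on inward segments give
$$
|||u|||_\rho+\|g\|_{\Gamma_k}\lesssim X,\qquad\|u\|_{\{0<\tau<C\eta\}}\lesssim\eta X.\tag{4.6}
$$
A tilde denotes restriction to $\Omega_k$ followed by extension by zero. The function $u^\circ=\min(1,\tau_+/\eta)\tilde u$ belongs to $H^1(\mathbb R^d)$, and
$$
\|\tilde u-u^\circ\|\lesssim\eta X,\qquad\|\rho\nabla u^\circ\|+\|\rho u^\circ/\tau\|\lesssim X.\tag{4.7}
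$$
The last term is bounded by Hardy's inequality on the same segments.

### 4.3 Reduction to a Single Band

Consider the uncut medium with period one. Its function space is $H^1_{\rm loc}(\mathbb R^d)$ in model (H). In model (F) it is the finite element space on the whole mesh, and we put $\sigma=I$.

**Lemma 4.3 (The Lowest Bloch Band).** On a fixed complex neighborhood of $\theta=0$ there are uniformly bounded analytic functions $\lambda(\theta)$ and $\phi(\cdot,\theta)\in H^1_{\rm per}$ with
$$
\phi(\cdot,0)=1,\qquad\lambda(\theta)=\theta\cdot\theta+O(|\theta|^3).
$$
For real $\theta$, the number $\lambda(\theta)$ is real, $e_\theta(y)=e^{i\theta\cdot y}\phi(y,\theta)$ belongs to the space, and $(\sigma\nabla e_\theta,\nabla w)=\lambda(\theta)(e_\theta,w)$ for all compactly supported $w$ in the space.

*Proof.* For model (H) this is classical [10]. In model (F), the map $T_\theta v=e^{i\theta\cdot y}\star v$ sends periodic functions to $\theta$-quasiperiodic ones. By Lemma 4.1 it is analytic in $\theta$ and within $O(|\theta|)$ of the identity in $H^1$ of a cell, uniformly in $p$. The two spaces have equal dimension, so $T_\theta$ is bijective for small $\theta$.

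Seek $e_\theta=T_\theta(1+v)$ with $v$ of mean zero, and test the bilinear cell equation with $T_{-\theta}w$. At $\theta=0$, the linearization in $(\lambda,v)$ is $\int\nabla v\cdot\nabla w-\lambda\int w$. Poincaré's inequality makes it uniformly invertible, so the analytic implicit function theorem applies with uniform constants. Periodization extends the equation to compactly supported test functions.

For small real $\theta$, the second cell eigenvalue is bounded below by min–max, so $\lambda(\theta)$ is the first. Conformity gives $\lambda(\theta)\ge|\theta|^2$. The piecewise linear interpolant $T_\theta1$ has Rayleigh quotient $|\theta|^2+O(|\theta|^3)$. ∎

Let $D=-i\nabla$. Choose real $\psi,\psi_1\in C_c^\infty(\mathbb R^d)$ with $\psi_1=1$ near $\operatorname{supp}\psi$. For small $\eta$, define
$$
\begin{aligned}
Bw(x)&=(2\pi)^{-d}\int e_{\eta\xi}(x/\eta)\,\psi(\xi)\hat w(\xi)\,d\xi,\\
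P(\xi)&=|\xi|^2+\psi_1(\xi)\bigl(\eta^{-2}\lambda(\eta\xi)-|\xi|^2\bigr).
\end{aligned}
$$
The function $P-|\xi|^2$ has fixed compact support, and it and all its derivatives are $O(\eta)$.

We use the majorant $w^\sharp=(1+|\cdot|)^{-d-10}*|w|$. Its values on any unit ball are comparable, and $\|\rho^mw^\sharp\|\lesssim\|\rho^mw\|$ for $|m|\le1$.

**Lemma 4.4 (Single-Band Equation).** The function $v=B^*\tilde u$ has Fourier support in $\operatorname{supp}\psi$ and satisfies
$$
(P(D)-1)v=B^*\tilde f+\psi(D)(g\,\delta_{\Gamma_k})+r,\tag{4.8}
$$
where $\delta_{\Gamma_k}$ is surface measure. With constants depending on $\psi$, the operator $B$ is bounded on $L^2$, and
$$
\|\rho^{-1}r\|\lesssim\eta^{1/2}X,\qquad\|\rho^m(v-\psi(D)\tilde u)\|\lesssim\eta\|\rho^mu\|\quad(m=0,1).\tag{4.9}
$$

*Proof.* The Taylor series of $\phi$ gives
$$
Bw=\psi(D)w+\sum_{\alpha\ne0}\eta^{|\alpha|}\phi_\alpha(x/\eta)D^\alpha\psi(D)w.
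$$
Here $\|\phi_\alpha\|_{H^1_{\rm per}}\le C^{|\alpha|}$ and $|D^\alpha\psi(D)w|\le C^{|\alpha|+1}w^\sharp$. On each period cell $Q$, therefore,
$$
\eta^{-1}\|Bw-\psi(D)w\|_Q+\|Bw\|_{H^1(Q)}\lesssim\|w^\sharp\|_Q.\tag{4.10}
$$
This bounds $B$ and, by duality, proves the second part of (4.9).

Let $W=Bw$ for a Schwartz function $w$. In model (H), Lemma 4.3 and Green's formula give
$$
(u,BP(D)w)=(u+f,W)+(g,W)_{\Gamma_k}.
$$
This is (4.8) with $(r,w)=(g,W-\psi(D)w)_{\Gamma_k}$.

In model (F), let $u_b$ be the sum of $\Pi_iu$ over the vertices of cut elements. Then $u-u_b$ extends by zero to a finite element function on the whole mesh, to which Lemma 4.3 applies. Combining that identity with $A(u,W)=(u+f,W)$ gives (4.8) with
$$
\begin{aligned}
(r,w)={}&(g,W-\psi(D)w)_{\Gamma_k}+(u,\partial_nW)_{\Gamma_k}-s(u,W)\\
&-(\nabla u_b,\nabla W)_{\Omega_k}+(u_b,BP(D)w)_{\Omega_k}.
\end{aligned}
$$
On cut elements $u_b=u$, and only their physical parts occur in the last two terms. On the other elements Lemma 4.1 applies. Thus (4.6) gives $\|u_b\|_{H^1(\Omega_k)}\lesssim X$.

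All terms are supported in a layer $S=\{|\tau|<C\eta\}$. Lemma 2.1 gives $\|\partial_nW\|_{\Gamma_k}\lesssim p\eta^{-1/2}\|\nabla W\|_S$, and $\|W\|_s\lesssim\|\nabla W\|_S$. In both models, (4.10) and the trace inequality give $\|W-\psi(D)w\|_{\Gamma_k}\lesssim\eta^{1/2}\|w^\sharp\|_S$. Using (4.6), we conclude that
$$
|(r,w)|\lesssim X\|w^\sharp\|_S\lesssim\eta^{1/2}X\|\rho w\|.\qquad∎
$$

### 4.4 The Inward Multiplier

It remains to exclude concentration of $u$ near $\Gamma_k$. Errors of size $\eta\|u\|^2$ would be too large for this purpose. Every error below instead carries the weight $\rho^2$ or the factor $1/k$.

**Theorem 4.5 (Uniform Flux Estimate).** There is $\delta_0>0$ such that, for $1\le k\le\delta_0/h$ and $u\in\mathcal H_h(2k)$,
$$
\|\rho u\|+\|g\|_{\Gamma_k}\lesssim k^{-1/2}\bigl(\|u\|+k\|f\|\bigr).\tag{4.11}
$$
In the original variables,
$$
\|\gamma_hu\|_\Gamma\lesssim k\|u\|_\Omega+\|(L_h-k^2)u\|_\Omega.
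$$

*Proof.* For bounded $k$ this follows from (4.6), so let $k$ be large. Take $\psi(\xi)=\psi_0(\xi/K)$ with $\psi_0=1$ near zero and $K\ge1$. Constants $C_K$ may depend on $K$, and constants $C$ may not. By (4.7) and (4.9),
$$
\|\rho(v-\psi(D)u^\circ)\|\le C_K\eta X,\qquad\|\rho(u^\circ-\psi(D)u^\circ)\|\le CK^{-1}X.\tag{4.12}
$$

*The multiplier.* Choose a smooth real function $\beta$ with $\beta(\tau)=(1+\tau)^{-1}$ for $\tau\ge0$ and $\beta=0$ for $\tau\le-1$. Set $b=\beta^2$, and let $\Theta''=b$ with $\Theta(0)=\Theta'(0)=0$. Let $\chi$ be a fixed cutoff function of $\tau/k$, equal to one near zero and supported where $\tau$ is smooth. Put
$$
\Phi=\chi\Theta(\tau),\qquad N=\chi\nabla\tau,\qquad\mathcal Z=[P(D),\Phi].
$$
Since $\partial^\alpha\tau=O(k^{1-|\alpha|})$ on $\operatorname{supp}\chi$,
$$
\begin{gathered}
|\nabla\Phi|\lesssim\min(1,|\tau|),\qquad\nabla^2\Phi=b\,N\otimes N+O(k^{-1}),\\
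\Delta^2\Phi=b''+O(k^{-1}),\qquad|\nabla^4\Phi|\lesssim\rho^2+k^{-1}.
\end{gathered}
$$
The operator $\mathcal Z$ is skew-symmetric. Therefore
$$
I:=-([P(D),\mathcal Z]v,v)=-2\operatorname{Re}\bigl((P(D)-1)v,\mathcal Zv\bigr).\tag{4.13}
$$

*Lower bound.* Let $\mathcal E$ denote any term bounded in modulus by $C_K(\eta\|\rho v\|^2+k^{-1}\|v\|^2)$. The double commutator has Fourier kernel $(2\pi)^{-d}(P(\xi)-P(\zeta))^2\hat\Phi(\omega)$, where $\omega=\xi-\zeta$. At fixed $\xi+\zeta$, the function
$$
(P(\xi)-P(\zeta))^2-(\omega\cdot\nabla P(\xi))(\omega\cdot\nabla P(\zeta))
$$
is even in $\omega$ and has no constant or quadratic term. For $P=|\xi|^2$ it equals $|\omega|^4$. Hence it equals $|\omega|^4+\sum_{|\alpha|=4}\omega^\alpha r_\alpha(\xi,\zeta)$, with $r_\alpha=O(\eta)$ in $C^\infty_{\rm loc}$.

We may multiply $r_\alpha$ by $\psi_1(\xi)\psi_1(\zeta)$. Fourier inversion then bounds its contribution by $C_K\eta\int|\nabla^4\Phi|(v^\sharp)^2$. With $P_j=(\partial_jP)(D)$ and $V=\sum_jN_jP_j$, we obtain
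$$
I=\|\beta Vv\|^2-\int b''|v|^2+\mathcal E.
$$
Expanding $\|\beta Vv-2i\beta'v\|^2\ge0$ gives
$$
\|\beta Vv\|^2\ge-i\sum_j([b'N_j,P_j]v,v)-4\|\beta'v\|^2.
$$
The operator $P_j-2D_j$ has a Schwartz convolution kernel of size $O(\eta)$, and $|\nabla(b'N_j)|\lesssim\rho^2+k^{-1}$. The commutator term is therefore $2\int b''|v|^2+\mathcal E$. It follows that
$$
I\ge\int(b''-4\beta'^2)|v|^2+\mathcal E.
$$
The coefficient equals $2\rho^2$ in $\Omega_k$ and is $O(\rho^2)$ outside. By (4.7) and (4.12), for $\eta$ small in terms of $K$,
$$
I\ge2\|\rho u\|^2-(CK^{-1}+C_K\eta)X^2-C_Kk^{-1}\|u\|^2.\tag{4.14}
$$

*Upper bound.* Insert (4.8) in (4.13). Since $|\mathcal Zv|\le C_Kv^\sharp$, the terms containing $f$ and $r$ contribute at most $C_K(\|f\|\|u\|+\eta^{1/2}X^2)$.

The remaining term is $(g,\psi(D)\mathcal Zv)_{\Gamma_k}$. By (4.12), replacing $\mathcal Zv$ with
$$
y=-(2\nabla\Phi\cdot\nabla+\Delta\Phi)\psi(D)u^\circ
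$$
changes it by at most $C_K\eta X^2$. We have
$$
|y|\le C\bigl(|\tau|\,|\nabla\psi(D)u^\circ|+|u^\circ|+|u^\circ-\psi(D)u^\circ|\bigr).
$$
Thus (4.7) and (4.12) give $|y|=(|\tau|+K^{-1})y_1$ with $\|\rho y_1\|\le CX$.

If $x\in\Gamma_k$, then $|\tau(x')|\le|x-x'|$. Consequently
$$
|\psi(D)y(x)|\le K^{-1}\int K^dG(K(x-x'))y_1(x')\,dx'
$$
for a fixed rapidly decreasing $G\ge0$. Moreover, $\int_{\Gamma_k}K^dG(K(x-x'))\,dx\le CK\rho(x')^2$. Cauchy–Schwarz gives $\|\psi(D)y\|_{\Gamma_k}\le CK^{-1/2}X$. Together with (4.6), this proves
$$
|I|\le(CK^{-1/2}+C_K\eta^{1/2})X^2+C_K\|f\|\|u\|.\tag{4.15}
$$

Combine (4.14) and (4.15). Choose first $K$ large and then $\delta_0$ small. Absorption gives $X^2\lesssim k^{-1}\|u\|^2+k\|f\|^2$, and (4.6) gives (4.11). ∎

## 5 Observability Analysis

### 5.1 Limit Measures

Fix $T_1>0$. Let $\mu$ be a nonnegative measure on $(0,T_1)\times\overline\Omega\times\{|\xi|=1\}$ whose time marginal is Lebesgue measure. Let $\mu_1$ be a nonnegative Radon measure on $(0,T_1)\times\Gamma\times\{|\xi|\le1\}$. We call the pair *admissible* if
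$$
\int(\partial_ta+\xi\cdot\nabla_xa)\,d\mu=\int n(x)\cdot\nabla_\xi a\,d\mu_1
\qquad\forall a\in C_c^\infty((0,T_1)\times\mathbb R^{2d}).\tag{5.1}
$$

**Lemma 5.1 (Limits of Narrow-Band Waves).** Fix $R>0$. Consider a sequence with $k\to\infty$ and $kh\to0$, along which the degree and the cut may vary. Let $u_0$ have unit $L^2(\Omega)$-norm and $\sqrt{L_h}$-spectrum in $[k-R,k+R]$. Then there is an admissible pair with
$$
\mu_1\{x\in\Gamma_0\}\le C_0\limsup k^{-2}\int_0^{T_1}\|\gamma_he^{-it\sqrt{L_h}}u_0\|_{\Gamma_0}^2\,dt,\tag{5.2}
$$
where $C_0$ is independent of $R$.

*Proof.* Dilate $e^{-it(\sqrt{L_h}-k)}u_0$ as in Section 4, and normalize the resulting function $u(t)$ in $L^2(\Omega_k)$. The spectral theorem and (4.11) give, with constants depending on $R$,
$$
f=2ik^{-1}\partial_tu+O(k^{-2}),\qquad\|f\|\lesssim k^{-1},\qquad X+\|g\|_{\Gamma_k}\lesssim k^{-1/2}.\tag{5.3}
$$
We pass to subsequences whenever needed.

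*Interior transport.* Let $\operatorname{Op}(a)$ be the Weyl operator with symbol $a(t,x/k,\xi)$. The semiclassical calculus [27, Chapters 4–5] provides $\mu\ge0$ such that
$$
\int(\operatorname{Op}(a)\tilde u,\tilde u)\,dt\to\int a\,d\mu.
$$
This measure lies over $\overline\Omega$. By (4.8), (4.9) and (5.3), it is carried by $|\xi|=1$. No mass is lost, because $\|\tilde u-u^\circ\|\to0$ and $u^\circ$ is bounded in $H^1$. Its time marginal is therefore Lebesgue measure.

Let $a$ be real, and choose $\psi=1$ near its frequency support. Equation (4.8) becomes
$$
\partial_tv=-\tfrac{ik}{2}\bigl((P(D)-1)v-\psi(D)(g\delta_{\Gamma_k})-r\bigr)+O(k^{-1}).
$$
Integrate the time derivative of $(\operatorname{Op}(a)v,v)$, using
$$
ik[P(D),\operatorname{Op}(a)]=\operatorname{Op}(\nabla P\cdot\nabla_xa)+O(k^{-1}).
$$
By (4.9) and (5.3), the term containing $r$ is $O(\eta^{1/2})$, and $v$ may be replaced by $\psi(D)\tilde u$ in the boundary term.

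Set $\check a(t,x,z)=(2\pi)^{-d}\int a(t,x,\xi)e^{-iz\cdot\xi}d\xi$. The kernel of $\psi(D)\operatorname{Op}(a)\psi(D)$ at $(y,y+z)$ equals $\check a(t,y/k,z)$, up to $k^{-1}$ times a rapidly decreasing function of $z$. Hence
$$
\int(\partial_ta+\xi\cdot\nabla_xa)\,d\mu=-\operatorname{Im}\mathcal K(\check a),\tag{5.4}
$$
where $\mathcal K$ is the first of the two limits
$$
\begin{aligned}
\mathcal K(c)&=\lim k\int_0^{T_1}\!\!\int_{\Gamma_k}\overline{g(t,y)}\int c(t,y/k,z)\,\tilde u(t,y+z)\,dz\,dy\,dt,\\
\Lambda(c)&=\lim k\int_0^{T_1}\!\!\int_{\Gamma_k}\overline{g(t,y)}\int_{\Gamma_k}c(t,y/k,y'-y)\,g(t,y')\,dy'\,dy\,dt.
\end{aligned}
$$

*Boundary profiles.* By (5.3) and Cauchy–Schwarz, the measures in these two sequences have variation $O(M^{d+2})$ on $|z|\le M$, for $M\ge1$. The limits thus exist for continuous $c$ that decrease rapidly in $z$. Disintegrate them over a common finite measure $m(dt,dx)$ into tempered measures $\mathcal K_{t,x}$ and $\Lambda_{t,x}$ in $z$. For $m$-almost every $(t,x)$, the following hold.

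1. The measure $\mathcal K_{t,x}$ is supported in $z\cdot n(x)\le0$, and $\Lambda_{t,x}$ in $z\cdot n(x)=0$. Indeed, $\Omega_k-y$ converges locally to a half-space when $y/k\to x$.
2. We have $(-\Delta_z-1)\mathcal K_{t,x}=\Lambda_{t,x}$. To see this, integrate (4.8) against $c(\cdot-y)$, where $\hat c\in C_c^\infty$ and $\psi=1$ on a sufficiently large ball. Replace $P$ by $|\xi|^2$ and $v$ by $\tilde u$, and omit $f$ and $r$. By (4.9) and (5.3), the error is $o(k^{-1/2})$ in $L^2(\Gamma_k)$ as a function of $y$.
3. The measure $\Lambda_{t,x}$ is positive definite. For continuous compactly supported $\chi\ge0$ and a Schwartz function $c_1$, the nonnegative quantity
$$
k\iint\chi(t,w/k)\Bigl|\int_{\Gamma_k}c_1(y-w)g(t,y)\,dy\Bigr|^2dw\,dt
$$
converges to $\Lambda(\chi c)$, where $c(z)=\int c_1(w+z)\overline{c_1(w)}\,dw$.

Countable dense families of test functions make the exceptional null set common to all tests.

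Write $z=z'-z_nn(x)$, so that $z_n$ is the inward coordinate. The Bochner–Schwartz theorem gives a tempered measure $\nu=\nu_{t,x}\ge0$ on the tangent plane with
$$
\Lambda_{t,x}=\delta(z_n)\int e^{iz'\cdot\xi'}\nu(d\xi').
$$
After Fourier transformation in $z'$, property 2 is an ordinary differential equation in $z_n$. It has exactly one solution vanishing for $z_n<0$, namely
$$
-\mathbf 1_{z_n>0}\,\frac{\sin\kappa z_n}{\kappa}\,\nu(d\xi'),\qquad\kappa^2=1-|\xi'|^2.
$$
For $|\xi'|>1$ this has one sign and grows exponentially. Since $\mathcal K_{t,x}$ is tempered, $\nu$ is supported in $|\xi'|\le1$.

*Reflection.* Since $a$ is real, $\check a(-z)=\overline{\check a(z)}$. Fourier inversion gives
$$
\begin{aligned}
\operatorname{Im}\int_{z_n>0}\check a(z)e^{iz'\cdot\xi'}\frac{\sin\kappa z_n}{\kappa}\,dz
&=\frac{a(\xi'+\kappa n)-a(\xi'-\kappa n)}{4\kappa}\\
&=\frac14\int_{-1}^1n\cdot\nabla_\xi a(\xi'+s\kappa n)\,ds.
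\end{aligned}
$$
Let $\mu_1$ be the image of $\frac14\,ds\,\nu_{t,x}(d\xi')\,m(dt,dx)$ under $\xi=\xi'+s\kappa n(x)$. Then (5.4) is (5.1).

Finally, a fixed multiple $c$ of $e^{-|z|^2}$ satisfies $\Lambda_{t,x}(c)\ge\nu_{t,x}\{|\xi'|\le1\}$. For $\chi\in C_c(\Gamma_0)$ with $0\le\chi\le1$, Schur's test gives
$$
\Lambda(\chi c)\le C_0\limsup k\int_0^{T_1}\|g\|_{k\Gamma_0}^2\,dt,
$$
because the points $y'\notin k\Gamma_0$ contribute nothing in the limit. The constant depends only on $\Omega$. Taking the supremum over $\chi$ and undoing the dilation proves (5.2). ∎

### 5.2 From Measures to Rays

We use Smirnov's decomposition theorem [24]. Let $J$ be a finite vector measure in Euclidean space whose divergence is a finite measure. Then $J=J_0+\int[c]\,d\pi(c)$, where $\operatorname{div}J_0=0$ and $\pi$ is a measure on simple oriented curves of finite length. Here $[c]$ is the unit tangent times arclength. There is no cancellation:
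$$
|J|=|J_0|+\int|[c]|\,d\pi,\qquad|\operatorname{div}J|=\int|\operatorname{div}[c]|\,d\pi.
$$

**Lemma 5.2 (Geometric Lower Bound).** Assume (G) and let $T_1>T_0$. There is $c_0>0$ such that every admissible pair satisfies $\mu_1\{x\in\Gamma_0\}\ge c_0$.

*Proof.* Test (5.1) with $\zeta(t)\,n(x)\cdot\xi$, after smooth extension and truncation. This bounds $\mu_1$ on compact time intervals, uniformly over admissible pairs. If the lemma fails, a weak limit therefore gives an admissible pair with $\mu_1\{x\in\Gamma_0\}=0$.

Choose $\zeta\in C_c^\infty(0,T_1)$ that increases to one, remains one on an interval of length $T_0$, and then decreases. In the variables $(t,x,\xi)$, set
$$
J=\zeta(t)\bigl(\mu,\ \xi\mu,\ -n\mu_1\bigr).
$$
By (5.1), $\operatorname{div}J=\zeta'\mu\ne0$. Absence of cancellation implies that almost every curve in the decomposition joins $\{\zeta'>0\}$ to $\{\zeta'<0\}$ and follows the direction of $J$. Almost every curve also spends zero length in a prescribed $|J|$-null set.

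We may thus choose a curve over $\overline\Omega$ whose arclength derivatives satisfy
$$
\dot t=\alpha,\qquad\dot x=\alpha\xi,\qquad\dot\xi=-\alpha_1n(x),\qquad\alpha,\alpha_1\ge0.
$$
Almost everywhere on it, $|\xi|=1$ where $\alpha>0$, and $x\in\Gamma\setminus\Gamma_0$ where $\alpha_1>0$. Hence $x$ is a Lipschitz function of $t$ with unit speed. Integration by parts along the curve gives $x''=-n(x)\mathfrak m$, where $\mathfrak m$ is the image under $t$ of $\alpha_1$ times arclength. This ray has duration at least $T_0$ and violates (G). ∎

### 5.3 Observability and Control

**Theorem 5.3 (Uniform Boundary Observability).** Assume (G) and let $T>T_0$. In each of the models (F) and (H), there are $\delta,h_1,c,C>0$ such that (1.1) holds for all $h\le h_1$ and all solutions of $u''+L_hu=0$ with values in $\mathcal H_h(\delta/h)$. In model (F), these constants are independent of $p$ and the cut.

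*Proof. Upper bound.* Split (2.2) into parts $u^j$ with $|\omega|\in(j-1,j]$. Theorem 4.5 with $k=j$ gives $\|\gamma_hu^j(t)\|_\Gamma^2\lesssim E(u^j)$ for all $t$. Multiply by a Schwartz function of $t$ that has compact Fourier support and modulus at least one on $[0,T]$. The resulting Fourier supports have bounded overlap, so Plancherel's theorem gives the upper bound in (1.1). The same bound holds on every interval of length $T$.

*Narrow bands.* Fix $T_1\in(T_0,T)$ and a closed interval $I\subset(0,T)$ of length $T_1$. Put $c_1=c_0/(2C_0)$. For each $R\ge1$ there are $k_1>R$ and $\delta_1>0$ such that
$$
\int_I\|\gamma_hw\|_{\Gamma_0}^2\,dt\ge c_1k^2\sum_\omega\|w_\omega\|_\Omega^2\tag{5.5}
$$
whenever $k_1\le|k|\le\delta_1/h$ and the wave $w$ has frequencies in $[k-R,k+R]$. Otherwise a sequence of counterexamples would contradict Lemmas 5.1 and 5.2. Negative $k$ reduce to positive $k$ by conjugation. The constant $c_1$ does not depend on $R$.

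*Summation.* Choose a real $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=1$, and set
$$
u^{(k)}(t)=\sum_\omega\chi\Bigl(\frac{\omega-k}{R}\Bigr)e^{-i\omega t}u_\omega.
$$
Plancherel's theorem in $k$ gives
$$
\frac1R\int\|\gamma_hu^{(k)}(t)\|_{\Gamma_0}^2\,dk=\int\|\gamma_hu(t+s/R)\|_{\Gamma_0}^2\,\frac{|\hat\chi(s)|^2}{2\pi}\,ds.
$$
The weight on the right is a rapidly decreasing probability density. Integrate over $t\in I$. On the right, use the upper bound already proved for those $s$ with $I+s/R\not\subset(0,T)$. On the left, use (5.5). If $\delta/h+R\le\delta_1/h$, the result is
$$
\frac{c_1}{4}\sum_{|\omega|\ge k_1+R}\omega^2\|u_\omega\|_\Omega^2\le\int_0^T\|\gamma_hu\|_{\Gamma_0}^2\,dt+CR^{-1}E(u).
$$
Fix $R$ large, and then $\delta$ and $h_1$ small. The values $|\omega|$ are bounded below, so $\sum_\omega\|u_\omega\|_\Omega^2\lesssim\int_0^T\|u\|_\Omega^2\,dt$. We obtain
$$
E(u)\lesssim\int_0^T\|\gamma_hu\|_{\Gamma_0}^2\,dt+\int_0^T\|u\|_\Omega^2\,dt.\tag{5.6}
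$$

*Low frequencies.* Suppose that the lower bound in (1.1) fails for every $h_1$. Then there are waves $u_j$ with $h_j\to0$ and $E(u_j)=1$ whose observations tend to zero. A subsequence converges in $C_{\rm loc}(\mathbb R;L^2(\Omega))$ to a function $u$ of finite energy. By (5.6), $u\ne0$.

For $\zeta\in C_c^\infty(\mathbb R)$, write $u_j[\zeta]=\int\zeta u_j\,dt$. Then
$$
(L_{h_j}+1)u_j[\zeta]=u_j[\zeta-\zeta''],
$$
and the right side is bounded in $H^1$ and convergent in $L^2$. It follows that $u[\zeta]\in H_0^1(\Omega)$, that $(1-\Delta)u[\zeta]=u[\zeta-\zeta'']$, and that $\gamma_{h_j}u_j[\zeta]\rightharpoonup\partial_nu[\zeta]$ in $L^2(\Gamma)$. In model (F), this is (4.3) with $k=1$. In model (H), it follows from the weak convergence of solutions and fluxes in periodic homogenization [23], Green's formula and (4.2).

Thus $u$ belongs to the space $\mathcal N$ of finite-energy Dirichlet solutions of $u''=\Delta u$ with $\partial_nu=0$ on $(0,T)\times\Gamma_0$. We show that $\mathcal N=\{0\}$.

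The choice $\sigma=I$ in model (H), with $h\to0$ and density, gives (5.6) for the ordinary wave equation and any time greater than $T_0$. Compactness then makes $\mathcal N$ finite dimensional. Applying (5.6) on a slightly shorter interval to difference quotients shows that $\partial_t$ preserves $\mathcal N$. An eigenvector of $\partial_t$ would give a Dirichlet eigenfunction with zero Cauchy data on $\Gamma_0$, which unique continuation excludes. Hence $\mathcal N=\{0\}$, a contradiction. ∎

A Dirichlet control $q$ on $(0,T)\times\Gamma_0$ acts on a state $y$ through
$$
(y'',w)_\Omega+(y,L_hw)_\Omega=-(q,\gamma_hw)_{\Gamma_0}\tag{5.7}
$$
for all eigenfunctions $w$. This is the Nitsche formulation in model (F) and the definition by transposition in model (H).

**Corollary 5.4 (Controls and Eigenfunctions).** Under the assumptions of Theorem 5.3, the following hold.

1. For initial data $(y_0,y_1)$, there is a control with
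$$
\|q\|_{(0,T)\times\Gamma_0}\lesssim\|y_0\|_\Omega+\|L_h^{-1/2}y_1\|_\Omega
$$
for which the projections of $y(T)$ and $y'(T)$ onto $\mathcal H_h(\delta/h)$ vanish.
2. If $L_h\varphi=\lambda\varphi$, $\|\varphi\|_\Omega=1$ and $\lambda\le\delta^2h^{-2}$, then
$$
\lambda\lesssim\|\gamma_h\varphi\|_{\Gamma_0}^2\le\|\gamma_h\varphi\|_\Gamma^2\lesssim\lambda.
$$

*Proof.* By (1.1) and the Riesz theorem, there is a filtered wave $u$ with
$$
\int_0^T(\gamma_hu,\gamma_hw)_{\Gamma_0}\,dt=(y_1,w(0))_\Omega-(y_0,w'(0))_\Omega
$$
for all filtered waves $w$. The control $q=\gamma_hu|_{\Gamma_0}$ satisfies the stated bound. By (5.7), $(y',w)_\Omega-(y,w')_\Omega$ vanishes at time $T$ for every such $w$, which proves the first assertion. For the second, apply (1.1) to $e^{-i\sqrt\lambda t}\varphi$. ∎

## 6 Conclusions

Cutting a periodic medium along a smooth boundary preserves boundary observability up to a fixed multiple of the inverse period. The single-band reduction confines the effect of the cut to a weighted boundary error, and the inward multiplier absorbs that error. The result holds for cut finite elements of every degree and for periodic coefficients, under the control condition of the limit equation and for every larger time.

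The constant $\delta$ is obtained by compactness and is not explicit. We do not determine how its best value grows with $p$. Periodicity is used in Lemmas 4.3 and 4.4, so the theorem makes no assertion about unstructured meshes.
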